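\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\hh}{\mathsf h}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
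\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Density for non-uniform lattices in real semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the weak injective radius property bounds the non-tempered
spectrum of congruence subgroups of any non-uniform arithmetic lattice, with
no loss in the parameter. Golubev and Kamber left this case open. The bound
holds for cusp forms uniformly in compact families, and for the whole discrete
spectrum one representation at a time. We verify the hypothesis for the
principal congruence subgroups of $\Sp_{2n}(\Z)$, and so obtain the
Sarnak--Xue exponent for Siegel modular groups of every genus and level. The
main step moves approximate eigenfunctions out of the cusps by self-coverings
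attached to one small prime.
\end{abstract}

\section{Introduction}

Let $\bG$ be a simply connected, almost $\Q$-simple group which is isotropic
over $\Q$. Restrictions of scalars from number fields are allowed. Put
$G=\bG(\R)$ and fix a maximal compact subgroup $K$. A \emph{congruence
subgroup} is a group $\bG(\Q)\cap U$ with $U\subset\bG(\A_f)$ compact and open;
it is a non-uniform lattice in $G$. Fix one such group $\Gamma_1$, let
$(\Gamma_N)$ be any family of congruence subgroups inside it, and write
$V_N=[\Gamma_1:\Gamma_N]$.

For $\pi$ in the unitary dual $\widehat G$, let $m_\cusp(\pi,\Gamma_N)$ and
$m_\disc(\pi,\Gamma_N)$ be its multiplicities in the cuspidal and discrete
parts of $L^2(\Gamma_N\backslash G)$. Let $p(\pi)$ be the infimum of those
$p\geq2$ such that its $K$-finite coefficients lie in $L^p(G)$, and let
$\Lambda(\pi)$ be one plus the absolute value of its Casimir eigenvalue. For
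$\cA\subset\widehat G$ put
\[
 M_\cusp(\cA,\Gamma_N,p)=\sum_{\pi\in\cA,\ p(\pi)\geq p}m_\cusp(\pi,\Gamma_N),
\]
and let $\cA_L$ be the set of spherical $\pi$ with $\Lambda(\pi)\leq L$.

The weak injective radius property (Definition~\ref{def:wirp}) is a bound for
the number of short elements in the conjugates of $\Gamma_N$. For cocompact
lattices it is known to control multiplicities \cite{SX,GK,Lutsko}. Golubev and
Kamber ask, at the end of \cite[Section~1]{GK}, for its spectral consequences
in the non-uniform case. They identify the obstacle: a non-tempered form might
keep almost all of its mass in the cusps, where the property gives no useful
information. Our first theorem removes this obstacle in every rank.

\begin{theorem}\label{thm:main}
Suppose that $(\Gamma_N)$ has the weak injective radius property with parameter
$0<\alpha\leq1$, and let $\epsilon>0$.
\begin{enumerate}
\item For every $\pi\in\widehat G$,
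\[
 m_\disc(\pi,\Gamma_N)\ll_{\pi,\epsilon}V_N^{1-\alpha(1-2/p(\pi))+\epsilon}.
\]
\item For every precompact $\cA\subset\widehat G$, uniformly in $p\geq2$,
\[
 M_\cusp(\cA,\Gamma_N,p)\ll_{\cA,\epsilon}V_N^{1-\alpha(1-2/p)+\epsilon}.
\]
\item Uniformly in $L\geq1$ and $p\geq2$,
\[
 M_\cusp(\cA_L,\Gamma_N,p)\ll_\epsilon
 L^{\frac12\dim(G/K)+\epsilon}\,V_N^{1-\alpha(1-2/p)+\epsilon}.
\]
\end{enumerate}
The constants also depend on $\Gamma_1$, $\alpha$ and the constants in
Definition~\ref{def:wirp}.
\end{theorem}

The exponent of $L$ is, up to $\epsilon$, that of Weyl's law. For the Siegel
modular groups we verify the hypothesis with $\alpha=1$. This gives the
Sarnak--Xue multiplicity bound and the cuspidal density hypothesis without any
assumption.

\begin{theorem}\label{thm:siegel}
Let $n\geq1$, and let $\Gamma(q)$ be the principal congruence subgroup of level
$q\geq1$ in $\Sp_{2n}(\Z)$, with index $V_q$. For every irreducible unitary
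representation $\pi$ of $\Sp_{2n}(\R)$,
\[
 m_\disc(\pi,\Gamma(q))\ll_{\pi,\epsilon}V_q^{2/p(\pi)+\epsilon}.
\]
For precompact $\cA$, and uniformly in $p\geq2$ and $L\geq1$,
\[
 M_\cusp(\cA,\Gamma(q),p)\ll_{\cA,\epsilon}V_q^{2/p+\epsilon},\qquad
 M_\cusp(\cA_L,\Gamma(q),p)\ll_{n,\epsilon}L^{n(n+1)/2+\epsilon}V_q^{2/p+\epsilon}.
\]
\end{theorem}

Known counting estimates give a power saving for arbitrary level structures.

\begin{corollary}\label{cor:power}
If $G$ is almost simple, there is $\alpha=\alpha(\Gamma_1)>0$ such that the
three bounds of Theorem~\ref{thm:main} hold for all congruence subgroups of
$\Gamma_1$.
\end{corollary}

Residual representations are included in part~(1) only; we do not prove
uniformity in $\pi$ for them. The continuous spectrum is not counted.

\subsection*{Relation to previous work}

The exponent $2/p$ was proposed by Sarnak and Xue \cite{SX}. For cocompact
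lattices, Golubev and Kamber deduced the bound for a single representation from
the weak injective radius property \cite{GK}, and Lutsko recently deduced the
spherical density hypothesis \cite{Lutsko}. For non-compact real hyperbolic
manifolds, the mass in the ends was controlled by Gamburd \cite{Gamburd} and
Magee \cite{Magee}. There a non-tempered eigenvalue lies below the spectrum of
the cusp. In higher rank the cusps carry non-tempered spectrum themselves, so
this separation is not available.

For non-uniform lattices, sharp density theorems begin with Huxley's for
$\mathrm{SL}_2(\Z)$ \cite{Huxley}. The Kuznetsov formula has given spherical
cuspidal density for $\mathrm{SL}_n(\Z)$ \cite{Blomer,AB,ABN}, and has been
applied to certain level structures in genus two \cite{Man,Assing}. Endoscopy
gives bounds for cohomological representations, for example for $\mathrm{SO}_5$
\cite{EGG}. Arthur's trace formula gives limit multiplicities \cite{FLM}. Our
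argument uses none of these tools and makes no distinction between generic and
non-generic forms.

Several of its ingredients are borrowed. Cutting the space into pieces and
adding eigenvalue counts is the bracketing method of Donnelly \cite{Donnelly};
we use a discrete form of IMS localization \cite{Simon}. Hecke operators were
used against escape of mass by Soundararajan \cite{Sound}. Taking convolution
powers of one test function is in the spirit of \cite{CHH}. The count in
Section~\ref{sec:count} is organized by conjugacy classes, like the rank-one
analysis in \cite{FHMM}; see \cite{Sawin,LSZ} for recent work on integer
matrices with a given characteristic polynomial. The step which we believe to
be new is the descent in Section~\ref{sec:descent}.

\subsection*{Proof mechanism}

Fix a convolution operator $A$ which is large on the representations to be
counted. The counting hypothesis bounds the local trace of the powers of $A$,
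up to radius $2\alpha\log V_N$. Hence it bounds the dimension of any space of
functions on which $A$ is large, provided the functions are supported near a
fixed compact part of the base. Eigenfunctions, however, may live at heights as
large as a power of $V_N$.

We do not try to locate their mass. Instead we cut the relevant region into
$O((\log V_N)^r)$ pieces of bounded width, where $r$ is the $\Q$-rank, and move
each piece. The model is a cusp $\{z\sim z+q\}$ of a modular curve. The map
$z\mapsto pz$ is a locally isometric covering of this cusp by itself. Pulling
back along it preserves Rayleigh quotients and divides heights by $p$. In
general such coverings come from the centres of rational Levi subgroups, at a
prime $p$ outside the level. There is always such a prime of size
$O((\log V_N)^2)$, and so every piece can be brought down to a height that costs
only $V_N^\epsilon$.

For $\Sp_{2n}$, consider elements of $\Gamma(q)$ with $s$ distinct pairs of
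eigenvalues different from $1$. In the range of the hypothesis they lie in at
most about $q^{s(2n-s)}$ geometric conjugacy classes. In each class, the
congruence condition saves at least the same power of $q$.

\section{Preliminaries}

\subsection*{Notation}

Let $\mathfrak a$ be a Cartan subspace for $G$, with Weyl group $W$ and
half-sum of positive roots $\rho$. For $g\in K\exp(H)K$ with $H$ dominant, put
$\ell(g)=2\rho(H)$, and let $B_R=\{\ell\leq R\}$. The length $\ell$ is symmetric
and subadditive. The letter $C$ denotes constants which may change from line to
line. With $\Xi$ the Harish-Chandra function,
\[
 \vol B_R\ll(1+R)^C\ee^R,\qquad
 \ee^{-\ell/2}\leq\Xi\ll(1+\ell)^C\ee^{-\ell/2}.
\]
Let $\cF$ be a finite set of $K$-types, always taken to be closed under duals,
and let $e_\cF$ be the corresponding projection. If $\lambda_G$ is the left or
right regular representation, then \cite{CHH}
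\begin{equation}\label{eq:CHH}
 \norm{e_\cF\lambda_G(g)e_\cF}\ll_\cF\Xi(g).
\end{equation}
We write $\vartheta(\pi)=1-2/p(\pi)$. In Sections~\ref{sec:descent}
and~\ref{sec:count} the letter $p$ denotes a prime.

\subsection{The counting hypothesis}

\begin{definition}[\cite{GK}]\label{def:wirp}
The family $(\Gamma_N)$ has the \emph{weak injective radius property with
parameter $\alpha$} if there is $C_0$ such that, for every $\epsilon>0$ and
$0\leq d\leq2\alpha\log V_N-C_0$,
\[
 \frac1{V_N}\sum_{y\in\Gamma_N\backslash\Gamma_1}
 \#\{\gamma\in\Gamma_N:\ell(y^{-1}\gamma y)\leq d\}
 \ll_\epsilon V_N^\epsilon\ee^{d/2}.
\]
\end{definition}

Fix a minimal rational parabolic subgroup $P_0$ and a maximal split torus
$A_0\subset P_0$. Fix a maximal compact subgroup $K_f=\prod K_p$ of $\bG(\A_f)$
in good position, so that $\bG(\A)=P_0(\A)KK_f$. Intersecting each $\Gamma_N$
with $K_f$ changes $V_N$ by a bounded factor and cannot decrease
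multiplicities. It also preserves Definition~\ref{def:wirp}, since
$\bG(\Q)\cap K_f$ lies in finitely many cosets $\Gamma_1y$. We therefore assume
$\Gamma_1=\bG(\Q)\cap K_f$. Dropping the index $N$, write
$\Gamma=\bG(\Q)\cap U$ with $U\subset K_f$. By strong approximation,
\[
 V=[K_f:U],\qquad Y:=\Gamma\backslash G=\bG(\Q)\backslash\bG(\A)/U.
\]

\subsection{Reduction theory}

Let $\Delta$ be the set of simple roots of $A_0$, and put $r=\abs\Delta$. For
$\beta\in\Delta$, let $P_\beta$ be the standard maximal parabolic whose
unipotent radical contains $\beta$. Choose an integer $n_0\geq1$ and
cocharacters $\eta_\beta$ of $A_0$ with
$\langle\beta',\eta_\beta\rangle=n_0\delta_{\beta\beta'}$. Let $\hh$ be the
logarithmic height on $\bG(\A)$ given by the Iwasawa decomposition, and put
\[
 \fS(c)=\{x\in\bG(\A):\beta(\hh(x))\geq-c\text{ for all }\beta\in\Delta\}.
\]
We use the following standard facts; see \cite{Borel}, \cite{Springer} and
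\cite[I.2]{MW}.
\begin{enumerate}
\item[(R1)] For a suitable $c_0>0$, the set $\fS=\fS(c_0)$ satisfies
$\bG(\A)=\bG(\Q)\fS$. The fibres of
$P_0(\Q)\backslash\fS\to\bG(\Q)\backslash\bG(\A)$ have bounded cardinality.
Modulo $P_0(\Q)$, every $x\in\fS$ is $\omega ak$, with $\omega$ in a fixed
compact subset of $P_0(\A)$, $a\in A_0(\R)^\circ$ and $k\in KK_f$.
\item[(R2)] For each $c$ there is $c'$ with the following property. If
$\gamma\in\bG(\Q)$ and $x,\gamma x\in\fS(c)$, then
$\norm{\hh(x)-\hh(\gamma x)}\leq c'$, and $\gamma\in P_\beta(\Q)$ whenever
$\beta(\hh(x))\geq c'$.
\item[(R3)] For $g\in G$ we have $\norm{\hh(xg)-\hh(x)}\ll1+\ell(g)$.
\end{enumerate}
Choose measurably a representative $x\in\fS$ of each $y\in Y$, and define
\[
 t(y)=(\beta(\hh(x)))_{\beta\in\Delta}\in\R^r,\qquad
 Y(T)=\{y:\abs{t(y)}_\infty\leq T\}.
\]
By (R2) and (R3), $t(yg)-t(y)$ is bounded in terms of $\ell(g)$. By (R1),
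\begin{equation}\label{eq:core}
 Y(T)\subset\bigcup_{y\in\Gamma\backslash\Gamma_1}\Gamma yB_{C(1+T)}.
\end{equation}

\subsection{The geometric trace bound}

A \emph{test function of type} $(R,\cF,D)$, where $R\geq1$, is a function
$f\in C_c^\infty(G)$ supported in $B_R$ such that
\[
 f=e_\cF*f*e_\cF,\qquad \norm{\lambda_G(f)}\leq1,\qquad
 \norm{\pi(f)}\leq D\quad(\pi\in\widehat G).
\]
Let $R_\Gamma(f)$ be its action on $L^2(Y)$, and put
$A=R_\Gamma(f)^*R_\Gamma(f)$. For $\Omega\subset Y$ and $\mu>0$, let
$\cN(\Omega,\mu)$ be the supremum of the dimensions of subspaces of
$L^2(\Omega)$ on which
\[
 \norm{R_\Gamma(f)u}\geq\mu\norm u.
\]
Until the end of Section~\ref{sec:descent}, constants may depend on
$R,\cF,D,\mu$ and $\epsilon$, but not otherwise on $f$.

\begin{lemma}\label{lem:trace}
Fix $C_1$ and let $T_0=C_1\log\log(20V)$. With
$\theta=\max\{0,2R^{-1}\log\mu\}$,
\[
 \cN(Y(T_0),\mu)\ll\norm f_2^2\,V^{1-\alpha\theta+\epsilon}.
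\]
\end{lemma}

\begin{proof}
For $j\geq1$ write $F=(f^**f)^{*j}=h^**h$, where $h$ is an alternating
convolution of $j$ factors $f^*$ and $f$. Then $\norm h_2\leq\norm f_2$. So $F$
is supported in $B_{2jR}$, and $\abs F\ll\norm f_2^2\,\Xi$ by \eqref{eq:CHH},
uniformly in $j$.

If $u$ is a unit vector with $\langle Au,u\rangle\geq\mu^2$, Jensen's inequality
gives $\langle A^ju,u\rangle\geq\mu^{2j}$. Taking the trace of the compression
of $A^j$ to $L^2(Y(T_0))$, we get
\[
 \mu^{2j}\cN(Y(T_0),\mu)\leq
 \int_{Y(T_0)}\sum_{\gamma\in\Gamma}F(x^{-1}\gamma x)\dd x .
\]
By \eqref{eq:core}, we may write $x=yg$ with $y\in\Gamma_1$ and
$\ell(g)\ll T_0$. Then $\ell(x^{-1}\gamma x)=\ell(y^{-1}\gamma y)+O(T_0)$, and
$\ee^{T_0}$ is a power of $\log(20V)$. Apply Definition~\ref{def:wirp} to each
shell $k\leq\ell<k+1$. The right-hand side is
$O(\norm f_2^2V^{1+\epsilon})$ as long as $jR\leq\alpha\log V-CT_0$.

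Take the largest such $j$ if $\mu>1$, and $j=1$ otherwise. If no $j\geq1$ is
permitted, then $V$ is bounded and the inequality with $j=1$ suffices.
\end{proof}

\section{Descent from the cusps}\label{sec:descent}

We now extend Lemma~\ref{lem:trace} from $Y(T_0)$ to $Y(T)$, losing only a power
of $T$. We then show that $T\ll\log(2V)$ is enough for the discrete spectrum.

\subsection{An auxiliary prime}

Fix $p_0$ so that, for $p\geq p_0$, the group $\bG$, the torus $A_0$ and the
standard parabolics have good models over $\Z_p$, and $K_p=\bG(\Z_p)$ has no
nontrivial continuous character.

\begin{lemma}\label{lem:prime}
There is a prime $p\geq p_0$ with $K_p\subset U$ and $p\ll(\log2V)^2$.
\end{lemma}

\begin{proof}
Let $S$ be the finite set of primes $p\geq p_0$ with $K_p\not\subset U$. For
$p\in S$, the normal subgroup $K_p$ has no fixed point on $K_f/U$. Its
invariants therefore make up at most half of the permutation representation on
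$K_f/U$. Averaging over irreducible constituents, weighted by dimension, we find
one which is nontrivial on $K_p$ for at least half of the primes in $S$. It is a
tensor product in which each of these local factors has dimension at least two.
Hence $2^{\abs S/2}\leq V$, and the lemma follows.
\end{proof}

\subsection{Self-coverings}

For a cube $Q\subset\R^r$, put $Y_Q=\{y\in Y:t(y)\in Q\}$.

\begin{lemma}\label{lem:cover}
Given $m_0$, there is $C_1$ such that every cube $Q$ of side at most $m_0$
satisfies
\[
 \cN(Y_Q,\mu)\leq\cN(Y(T_0),\mu),\qquad T_0=C_1\log\log(20V).
\]
\end{lemma}

\begin{proof}
Let $(\tau_\beta)$ be the lowest corner of $Q$, and let $b>0$ be a large
constant depending on $R$. Put $I=\{\beta:\tau_\beta\geq b\}$. If $I$ is empty,
then $Y_Q\subset Y(T_0)$ and we are done. Otherwise let
$P=\bigcap_{\beta\in I}P_\beta$, with standard Levi decomposition
$P=M\mathbf N$, and put
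\[
 Y_P=P(\Q)\backslash\bG(\A)/U.
\]
Let $E\subset Y_P$ be the image of the set of $x\in\fS$ such that
$\beta(\hh(x))\geq b$ for all $\beta\in I$. By (R2) and (R3), we can choose $b$
so that $Y_P\to Y$ is injective on $EB_R$. Pushing a function $u\in L^2(E)$
forward to $Y$ then preserves both its norm and the norm of its convolution
with $f$. The chosen representatives lift $Y_Q$ to a subset
$\widetilde Y_Q\subset E$.

Take $p$ from Lemma~\ref{lem:prime}. Then $U=U^pK_p$, and the Iwasawa
decomposition at $p$ gives
\[
 Y_P=P(\Q)\backslash\bigl(\bG(\A^p)/U^p\times P(\Q_p)/P(\Z_p)\bigr).
\]
For $\beta\in I$, let $j_\beta\geq0$ be the largest integer with
$\tau_\beta-n_0j_\beta\log p\geq b$. Set
\[
 a=\prod_{\beta\in I}\eta_\beta(p^{-j_\beta})\in M(\Q_p).
\]
This element is central in $M$ and satisfies $a^{-1}P(\Z_p)a\subset P(\Z_p)$.
Right multiplication by $a$ is therefore a well-defined map of
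$P(\Q_p)/P(\Z_p)$ onto itself. It commutes with left translations, and all its
fibres have cardinality $\kappa=[aP(\Z_p)a^{-1}:P(\Z_p)]$. As $P(\Q)$ acts
freely on $G$, it induces a $\kappa$-sheeted covering $\Psi:Y_P\to Y_P$ which
commutes with the right action of $G$. Thus
\[
 u\longmapsto\kappa^{-1/2}\,u\circ\Psi
\]
is an isometry of $L^2(Y_P)$ into itself that commutes with convolution by $f$.

Since $a$ is central in $M$, we have $\hh(xa)=\hh(x)+\hh(a)$ whenever
$x_p\in P(\Q_p)$. Moreover, $\beta(\hh(a))$ is $n_0j_\beta\log p$ for
$\beta\in I$ and zero for $\beta\notin I$. So every point of
$\Psi^{-1}(\widetilde Y_Q)$ has a representative $x'$ with
\[
 \beta(\hh(x'))\in
 \begin{cases}
 [\,b,\ b+m_0+n_0\log p\,],&\beta\in I,\\
 [\,-c_0,\ b+m_0\,],&\beta\notin I.
 \end{cases}
\]
Hence $\Psi^{-1}(\widetilde Y_Q)$ lies in $E$, and by (R2) its image lies in
$Y(T_0)$ for suitable $C_1$. Lifting, pulling back and pushing forward now gives
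an isometry $L^2(Y_Q)\to L^2(Y(T_0))$ which preserves
$\norm{R_\Gamma(f)u}$.
\end{proof}

\subsection{Localization}

\begin{proposition}\label{prop:descent}
There is $C_1$ such that, for all $T\geq0$ and $T_0=C_1\log\log(20V)$,
\[
 \cN(Y(T),\mu)\ll(1+T)^r\,\cN(Y(T_0),\mu/2).
\]
\end{proposition}

\begin{proof}
Choose $R_1$ so that $\abs{t(yg)-t(y)}_\infty\leq R_1$ for $g\in B_{2R}$. For
$j\in\Z^r$, let $E_j$ be multiplication by the indicator of
$\{t\in R_1(j+[0,1)^r)\}$. Then
\[
 A=\sum_{e\in\{-1,0,1\}^r}A_e,\qquad
 A_e=\sum_jE_{j+e}AE_j,\qquad \norm{A_e}\leq D^2.
\]
Let $m\geq1$ be an integer. Let $Q$ run over the cubes $R_1(j+[0,m)^r)$, with
$j\in\Z^r$, and let $E_Q$ be the projection onto $L^2(Y_Q)$. Counting the cubes
which contain one or two given cells, we find
\[
 m^{-r}\sum_QE_Q=1,\qquad
 m^{-r}\sum_QE_QAE_Q=\sum_e\prod_{i=1}^r\Bigl(1-\frac{\abs{e_i}}m\Bigr)A_e.
\]
The last operator differs from $A$ by at most $3^rrD^2/m$ in norm. Fix $m$ so
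that this is at most $3\mu^2/4$.

The map $u\mapsto(m^{-r/2}E_Qu)_Q$ is an isometry. It carries a subspace counted
by $\cN(Y(T),\mu)$ to one on which the quadratic form of $\bigoplus_QE_QAE_Q$ is
at least $\mu^2/4$. Only $O((1+T)^r)$ cubes occur. By the min--max principle,
$\cN(Y(T),\mu)\leq\sum_Q\cN(Y_Q,\mu/2)$, with the sum over these cubes. Apply
Lemma~\ref{lem:cover} to each term.
\end{proof}

\subsection{The mass estimate}

\begin{lemma}\label{lem:mass}
Let $\phi$ be a unit vector, with $K$-types in $\cF$, in a copy of $\pi$ inside
$L^2(Y)$. There is $c_\pi>0$, depending only on $\pi$ and $\bG$, such that for
$T\geq c_0$,
\[
 \int_{Y\setminus Y(T)}\abs\phi^2\leq
 O_\cF\bigl(\Lambda(\pi)V^2\ee^{-2T}\bigr)+O_\pi(\ee^{-c_\pi T}).
\]
The second term is absent if $\phi$ is cuspidal.
\end{lemma}

\begin{proof}
It suffices to bound, for each $\beta\in\Delta$, the integral of $\abs\phi^2$
over the part of $P_0(\Q)\backslash\fS$ where $\beta(\hh)>T$. Let $\mathbf N$ be
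the unipotent radical of $P=P_\beta$, put
$[\mathbf N]=\mathbf N(\Q)\backslash\mathbf N(\A)$, and let $\phi_P$ be the
constant term. The region is stable under left translation by $\mathbf N(\A)$,
so we may first average over $[\mathbf N]$.

Take $x=\omega ak$ in this region, as in (R1). Its finite part lies in a fixed
compact set. Hence $u\mapsto\phi(ux)$ is invariant under a subgroup of index at
most $V$ in a fixed compact open subgroup of $\mathbf N(\A_f)$. It is thus a
function on a connected cover, of degree at most $V$, of a fixed compact
nilmanifold. By Cheeger's inequality, the first nonzero eigenvalue of this cover
is $\gg V^{-2}$. Also, $\Ad(x_\infty^{-1})$ has norm $O(\ee^{-T})$ on the Lie
algebra of $\mathbf N(\R)$, because every root in $\mathbf N$ involves $\beta$.
Therefore
\[
 \int_{[\mathbf N]}\abs{\phi-\phi_P}^2(ux)\dd u
 \ll V^2\ee^{-2T}\int_{[\mathbf N]}\abs{\nabla\phi}^2(ux)\dd u.
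\]
Integrate in $x$, using the bounded fibres in (R1) and the bound
$\norm{\nabla\phi}_2^2\ll_\cF\Lambda(\pi)$. This gives the first term, and
finishes the cuspidal case.

For the constant term, let $\delta_P$ be the modulus character. For $x'$ with
$\beta(\hh(x'))=0$, put
\[
 \psi_{x'}(s)=\delta_P(\eta_\beta(\ee^s))^{-1/2}\,
 \phi_P(\eta_\beta(\ee^s)x'),\qquad s\geq0.
\]
The Harish-Chandra homomorphism shows that $\psi_{x'}$ solves a differential
equation with constant coefficients which depends only on the infinitesimal
character of $\pi$; see \cite[I.2--I.3]{MW}. The integral of $\abs{\phi_P}^2$
over the part of $P_0(\Q)\backslash\fS$ with $\beta(\hh)\geq0$ is
$\iint\abs{\psi_{x'}(s)}^2\dd s\dd x'$. It is $O(1)$ by Cauchy--Schwarz and
(R1). So almost every $\psi_{x'}$ is square-integrable.

The square-integrable solutions form a finite-dimensional space of exponentially
decaying functions. On this space,
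$\int_{T/n_0}^\infty\abs\psi^2\ll_\pi\ee^{-c_\pi T}\int_0^\infty\abs\psi^2$.
Integration in $x'$ gives the second term.
\end{proof}

\begin{proposition}\label{prop:count}
Let $f$ be a test function of type $(R,\cF,D)$, let $\mu>0$, and put
$\theta=\max\{0,2R^{-1}\log(\mu/4)\}$. For $L\geq1$,
\[
 \sum_{\Lambda(\pi)\leq L,\ \norm{\pi(f)}\geq\mu}m_\cusp(\pi,\Gamma)
 \ll\norm f_2^2\,L^\epsilon V^{1-\alpha\theta+\epsilon}.
\]
For each $\pi$ with $\norm{\pi(f)}\geq\mu$, we also have
$m_\disc(\pi,\Gamma)\ll_\pi\norm f_2^2\,V^{1-\alpha\theta+\epsilon}$.
\end{proposition}

\begin{proof}
Take $m$ mutually orthogonal irreducible subrepresentations of the kind being
counted. In each, choose a unit vector $\phi_i$ with $K$-types in $\cF$ and
$\norm{R_\Gamma(f)\phi_i}\geq\mu$. The vectors $R_\Gamma(f)\phi_i$ are
orthogonal, so $\norm{R_\Gamma(f)\phi}\geq\mu\norm\phi$ on the span of the
$\phi_i$.

Put $\xi=\mu/(2D)$; we may suppose $\mu\leq D$. By Lemma~\ref{lem:mass}, there
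is $T$ such that every $\phi_i$ has mass at most $\xi^2/2$ outside $Y(T)$. We
can take $T\ll\log(2LV)$ in the cuspidal case and $T\ll_\pi\log(2V)$ in the
discrete case. The quadratic form $\int_{Y\setminus Y(T)}\abs\phi^2$ then has
trace at most $m\xi^2/2$ on the span. So it is at most $\xi^2\norm\phi^2$ on a
subspace of dimension at least $m/2$.

On that subspace, the restriction map $\phi\mapsto u=\mathbf1_{Y(T)}\phi$ is
injective, and
\[
 \norm{R_\Gamma(f)u}\geq(\mu-D\xi)\norm\phi\geq\tfrac12\mu\norm u.
\]
Hence $m\leq2\cN(Y(T),\mu/2)$. Now apply Proposition~\ref{prop:descent} and
Lemma~\ref{lem:trace}.
\end{proof}

\section{Positive kernels}

The kernels in Lemma~\ref{lem:trace} are powers of $f^**f$, so it remains to
choose $f$. We say that a test function $f$ of type $(R,\cF,D)$ \emph{amplifies
$\pi$ at rate $\theta$} if
\[
 \norm{\pi(f)}>4\ee^{\theta R/2}.
\]
This condition is open in the Fell topology.

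\begin{lemma}\label{lem:one}
If $0\leq\theta<\vartheta(\pi)$, some test function amplifies $\pi$ at rate
$\theta$.
\end{lemma}

\begin{proof}
Choose $2<p_1<p_2<p(\pi)$ with $\theta<1-2/p_1$. By polarization, there is a
$K$-finite unit vector $v$ such that $\varphi(g)=\langle\pi(g)v,v\rangle$ is not
in $L^{p_2}$. Since $\ee^{-\ell/p_1}\in L^{p_2}$, there are elements $g$ of
arbitrarily large length with $\abs{\varphi(g)}\geq\ee^{-\ell(g)/p_1}$.

Let $\cF$ contain the $K$-types of $v$. By irreducibility and admissibility,
there is $u=e_\cF*u*e_\cF\in C_c^\infty(G)$ with $\pi(u)=\pi(e_\cF)$. The
function $u*\delta_g*u$ is supported in $B_R$ with $R=\ell(g)+O(1)$. Its norm in
$\pi$ is at least $\abs{\varphi(g)}$, and its norm in $\lambda_G$ is at most
$C\,\Xi(g)$ by \eqref{eq:CHH}. Dividing it by $C\,\Xi(g)$ gives a test function
$f$ with
\[
 \norm{\pi(f)}\gg R^{-C}\ee^{(1-2/p_1)R/2}.
\]
Take $\ell(g)$ large.
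\end{proof}

To treat families, let $H_i$ run over the generators of the extreme rays of the
positive chamber, scaled so that $2\rho(H_i)=1$. For
$\nu\in\mathfrak a_{\mathbb C}^*$ put
\[
 \Theta(\nu)=2\max_{w\in W}\max_i\operatorname{Re}(w\nu)(H_i).
\]
We use the classification by lowest $K$-types
\cite[Sections~6.5--6.6]{Vogan}. If $\tau$ is a lowest $K$-type of $\pi$, then
$\pi$ is the unique subquotient $J_\tau(\nu)$ containing $\tau$ of a
representation $\operatorname{Ind}(\sigma_\tau\otimes\ee^\nu)$. Here the
cuspidal parabolic and the discrete series $\sigma_\tau$ depend only on $\tau$,
and $\tau$ has multiplicity one in the induced representation. For every $\nu$,
the real part of the Langlands exponent of $J_\tau(\nu)$ is conjugate to
$\operatorname{Re}\nu$. The $L^p$ criterion
\cite[Theorem~8.48 and Proposition~8.61]{Knapp} therefore gives
\begin{equation}\label{eq:theta}
 \vartheta(J_\tau(\nu))=\Theta(\nu)
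\end{equation}
whenever $J_\tau(\nu)$ is unitary. The spherical case of \eqref{eq:theta} is
the polyhedral formula used in \cite{Lutsko}.

Let $\cA(\cF,L)$ be the set of $\pi\in\widehat G$ which contain a $K$-type from
$\cF$ and have $\Lambda(\pi)<L$. These sets are open and cover $\widehat G$, so
every precompact set lies in one of them.

\begin{proposition}\label{prop:compact}
Let $0\leq\theta'<\theta\leq1$. There are finitely many test functions such that
each $\pi\in\cA(\cF,L)$ with $\vartheta(\pi)\geq\theta$ is amplified at rate
$\theta'$ by one of them.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:one} and second countability, there is a sequence
$f_1,f_2,\dots$ which serves for all $\pi\in\widehat G$ with
$\vartheta(\pi)\geq\theta$. If the proposition fails, choose
$\pi_k\in\cA(\cF,L)$ with $\vartheta(\pi_k)\geq\theta$ which is not amplified by
$f_1,\dots,f_k$.

Only finitely many lowest $K$-types occur in $\cA(\cF,L)$, so we may assume
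$\pi_k=J_\tau(\nu_k)$ with $\tau$ fixed. By \eqref{eq:theta}, the real parts of
the $\nu_k$ are bounded. The Casimir bound then bounds their imaginary parts.
Pass to a subsequence with $\nu_k\to\nu$.

The function $g\mapsto\operatorname{tr}(e_\tau\pi(g)e_\tau)$ is the same for
$J_\tau(\nu)$ and for the full induced representation. It is therefore
continuous in $\nu$, locally uniformly in $g$. The limit function is positive
definite, so $J_\tau(\nu)$ is unitary and is a limit of the $\pi_k$. By
\eqref{eq:theta}, $\vartheta(J_\tau(\nu))\geq\theta$. Some $f_i$ amplifies
$J_\tau(\nu)$, and hence amplifies $\pi_k$ for all large $k$. This is a
contradiction.
\end{proof}

In the spherical case the type can be kept fixed as the eigenvalue grows.

\begin{proposition}\label{prop:spherical}
Let $0\leq\theta'<\theta\leq1$ and $L\geq1$. There are $O_G(1)$ bi-$K$-invariant
test functions, whose types are independent of $L$ and which satisfy
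$\norm f_2^2\ll L^{\frac12\dim(G/K)}$, such that each $\pi\in\cA_L$ with
$\vartheta(\pi)\geq\theta$ is amplified at rate $\theta'$ by one of them.
\end{proposition}

\begin{proof}
Let $u_L$ be a smooth bi-$K$-invariant probability density supported within
distance $cL^{-1/2}$ of $K$, with $\norm{u_L}_2^2\ll L^{\frac12\dim(G/K)}$. The
unit spherical vector of $\pi\in\cA_L$ has first derivatives of norm
$O(L^{1/2})$. So, for small $c$, the spherical transform satisfies
$\abs{\widehat u_L}\geq1/2$ on $\cA_L$. For an integer $k\geq1$, define
$f_{i,k}$ by
\[
 \widehat f_{i,k}(\nu)=\widehat u_L(\nu)\,\frac1{\abs W}
 \sum_{w\in W}\ee^{k(w\nu)(H_i)}.
\]
Its Abel transform is smooth and supported in
$\{H:2\rho(wH)\leq k+C\text{ for all }w\}$. By the Paley--Wiener theorem for
these polyhedra \cite{Anker}, $f_{i,k}$ is smooth and supported in $B_{k+C}$.
For imaginary $\nu$ we have $\abs{\widehat f_{i,k}}\leq\abs{\widehat u_L}\leq1$.
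Hence $\norm{\lambda_G(f_{i,k})}\leq1$ and
$\norm{f_{i,k}}_2\leq\norm{u_L}_2$. On the whole unitary dual its norm is at
most $\ee^{k/2}$.

Tur\'an's second main theorem \cite[Chapter~5]{Montgomery} states that, if
$\max_{j\leq h}\abs{z_j}=1$, then for every integer $m\geq0$,
\[
 \max_{m<k\leq m+h}\Bigl\lvert\sum_{j=1}^hz_j^k\Bigr\rvert
 \geq\Bigl(\frac h{8\ee(m+h)}\Bigr)^h.
\]
Let $\pi\in\cA_L$ have parameter $\nu$ and $\vartheta(\pi)\geq\theta$. Choose
$i$ attaining the maximum in $\Theta(\nu)$, and apply the inequality to the
rescaled numbers $\ee^{(w\nu)(H_i)}$. For some $m<k\leq m+\abs W$,
\[
 \abs{\widehat f_{i,k}(\nu)}\gg(1+m)^{-\abs W}\ee^{k\theta/2}.
\]
This exceeds $4\ee^{\theta'(k+C)/2}$ once $m$ is large in terms of
$\theta-\theta'$.
\end{proof}

\section{A symplectic lattice count}\label{sec:count}

In this section $\bG=\Sp_{2n}$ and $K_p=\Sp_{2n}(\Z_p)$. Constants depend only
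on $n$ and $\epsilon$.

\begin{proposition}\label{prop:symplectic}
For $0\leq d\leq2\log V_q$, the set
$\cC=\{\gamma\in\Gamma(q):\ell(\gamma)\leq d\}$ has
$O(q^\epsilon\ee^{d/2})$ elements.
\end{proposition}

We may assume $q\geq3$. For $\gamma\in\cC$,
\begin{equation}\label{eq:size}
 \prod_{k=1}^n\norm{{\textstyle\bigwedge^k}\gamma}=\ee^{\ell(\gamma)/2}
 \leq V_q\leq q^{n(2n+1)}.
\end{equation}
In particular, the entries of $\gamma$ are at most $q^C$. Each eigenvalue $t$ is
an algebraic unit, and $(t-1)/q$ is an algebraic integer; thus $t\neq-1$.

Let $s$ be the number of distinct pairs $\{t,t^{-1}\}$ of eigenvalues with
$t\neq1$. Over $\overline\Q$, the semisimple part of $\gamma$ has as centralizer
a Levi subgroup
\[
 \mathbf H=\Sp_{2m_0}\times\mathrm{GL}_{m_1}\times\dots\times\mathrm{GL}_{m_s}.
\]
Since $n-s=m_0+\sum_{j\geq1}(m_j-1)$, the number $\delta$ of positive roots
outside $\mathbf H$ satisfies
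\begin{equation}\label{eq:delta}
 \delta=n^2-m_0^2-\sum_{j\geq1}\binom{m_j}2\geq n^2-(n-s)^2=s(2n-s).
\end{equation}

\subsection{Characteristic polynomials}

\begin{lemma}\label{lem:polynomials}
The elements of $\cC$ with a given value of $s$ lie in
$O(q^{s(2n-s)+\epsilon})$ geometric conjugacy classes.
\end{lemma}

\begin{proof}
A characteristic polynomial accounts for $O(1)$ classes, so we count
polynomials. We may assume $s\geq1$. List the eigenvalues as $t_i^{\pm1}$ with
$\abs{t_1}\geq\dots\geq\abs{t_n}\geq1$, placing those equal to $1$ last. The
numbers
\[
 x_i=\frac{(t_i-1)^2}{q^2t_i}=\frac{t_i+t_i^{-1}-2}{q^2}
\]
are algebraic integers, so their elementary symmetric functions $c_k$ lie in
$\Z$. Put $M_k=\abs{t_1\cdots t_k}$. From $\abs{x_i}\leq4\abs{t_i}q^{-2}$ we get
$\abs{c_k}\ll M_kq^{-2k}$.

Let $n'\geq s$ be the number of nonzero $x_i$. Then $c_{n'}\neq0$, and hence
$M_{n'}q^{-2n'}\gg1$. As $M_k^{1/k}$ is nonincreasing, it follows that
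$M_kq^{-2k}\gg1$ for every $k\leq s$. As $M_k$ is nondecreasing,
\eqref{eq:size} gives $M_1\cdots M_s\leq q^{s(2n+1)}$. Restrict each $M_k$ to a
dyadic interval, in one of $O((\log q)^n)$ ways. The number of possible
$(c_1,\dots,c_s)$ is then
\[
 \ll\prod_{k\leq s}M_kq^{-2k}\leq q^{s(2n+1)-s(s+1)}=q^{s(2n-s)}.
\]

Finally, let $y_1,\dots,y_s$ be the distinct nonzero $x_i$, and fix their
multiplicities $m_j$. The coefficients $c_1,\dots,c_s$ determine the sums
$\sum_jm_jy_j^k$ for $k\leq s$. The Jacobian of these $s$ equations is a nonzero
multiple of a Vandermonde determinant. So the solutions with distinct $y_j$ are
isolated, and by B\'ezout's theorem there are at most $s!$ of them.
\end{proof}

\subsection{Local volumes}

Fix a geometric class $\cO$ which meets $\cC$. For a place $v$, write
$\gamma\in\cO(\Q_v)$ in Jordan form $\gamma=\sigma\exp e$. Let $\fh$ be the
centralizer of $\sigma$ in the Lie algebra, and $\fh^\perp$ its complement for
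the trace form. The number
\[
 D_\cO=\det(1-\Ad\sigma\mid\fh^\perp)
\]
is a nonzero integer of size at most $q^C$. The orbit map identifies the tangent
space of $\cO$ at $\gamma$ with $\fh^\perp\oplus\fh/\fh_e$. On the first summand
take the density of the trace form. On the second take the Liouville density of
$(Z,Z')\mapsto\operatorname{tr}(e[Z,Z'])$. Multiplying by $\abs{D_\cO}_v^{1/2}$
defines an invariant measure $m_v$ on $\cO(\Q_v)$.

Let $S_0$ consist of the primes dividing $qD_\cO$ and those below a sufficiently
large constant depending on $n$. For $p\notin S_0$, distinct eigenvalues remain
distinct modulo $p$. For such $p$, call $\gamma\in\cO(\Q_p)\cap K_p$ \emph{good}
if the rank of $\Ad\gamma-1$ does not drop modulo $p$, and \emph{bad} otherwise.
A good element keeps its Jordan type modulo $p$. Let $K_p(q)$ be the kernel of
reduction modulo $q$.

\begin{lemma}\label{lem:local}
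Uniformly in $\cO$, $q$ and $p$:
\begin{enumerate}
\item $m_p(\cO(\Q_p)\cap K_p(q))\ll\abs q_p^\delta$;
\item if $p\notin S_0$, the bad elements have measure $O(1/p)$;
\item $m_\infty(\cO(\R)\cap B_{d+2})\ll(1+d)^C\ee^{d/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We begin with a volume bound of the kind in \cite{Oesterle}. Let $E/\Q_p$
have bounded degree, and extend $\abs\cdot_p$ to $E$. Let $y_1,\dots,y_k$ be
rational functions on $\cO$, defined over $E$ and of bounded degree, where
$k=\dim\cO$. Then
\begin{equation}\label{eq:crofton}
 \int_{\cO(\Q_p),\ \abs{y_i}_p\leq r_i}\abs{\dd y_1\wedge\dots\wedge\dd y_k}_p
 \ll r_1\cdots r_k.
\end{equation}
Indeed, choose a $\Q_p$-basis $(\varepsilon_j)$ of $E$ which is orthogonal for
$\abs\cdot_p$, and write $y_i=\sum_jy_{ij}\varepsilon_j$. The $y_{ij}$ are
rational functions over $\Q_p$ of bounded degree, and
$\abs{y_{ij}\varepsilon_j}_p\leq r_i$ on the domain. Expand the wedge product
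into $O(1)$ terms. By B\'ezout's theorem, each map
$(y_{1j_1},\dots,y_{kj_k})$ has $O(1)$ nondegenerate points in a fibre. Changing
variables in each term proves \eqref{eq:crofton}.

Let $E$ be generated by the eigenvalues. The class $\cO$ contains an element
$z\exp e$, where $z$ is diagonal and its centralizer $\mathbf H$ is the Levi
factor of a standard parabolic $\mathbf H\mathbf N$. Here $\dim\mathbf N=\delta$.
We can take $e$ from a fixed finite list of rational nilpotent elements, with a
diagonal and dominant Jacobson--Morozov grading $\fh=\bigoplus\fh_j$. Let
$\mathbf Q$ be the parabolic with Lie algebra
$\fh_{\geq0}+\operatorname{Lie}\mathbf N$, and let $\overline{\mathbf U}$ be the
opposite unipotent radical.

The centralizer of $z\exp e$ lies in $\mathbf Q$, and its $\mathbf Q$-class is
open in $z\exp(\fh_{\geq2})\mathbf N$. So, for each integral Weyl
representative $w$, the formula
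\[
 \gamma=(w\bar u)\,z\exp(Z)u\,(w\bar u)^{-1},\qquad
 \bar u\in\overline{\mathbf U},\quad Z\in\fh_{\geq2},\quad u\in\mathbf N,
\]
defines rational coordinates of bounded degree on $\cO$. In root coordinates,
$m_p$ has density
\[
 \abs{J(Z)}_p\,\abs{\dd\bar u\dd Z\dd u}_p,
\]
where $J$ belongs to a fixed finite list of polynomials with algebraic
coefficients. To see this, use Rao's formula \cite{Rao} for the nilpotent orbit
in $\fh$, in which $J$ is a constant times a Pfaffian on $\fh_1$. The factor
$\abs{D_\cO}_p^{1/2}$ is exactly the Jacobian of conjugation by $\mathbf N$,
since the eigenvalues of $z$ are units.

Every $E$-point of $\bG/\mathbf Q$ is $w\bar u\mathbf Q$ with $\bar u$ integral,
for some $w$. If $\gamma\in K_p(q)$, then in this chart $z\exp(Z)u$ is integral
and congruent to $1$ modulo $q$. Hence the $\delta$ coordinates of $u$ have size
at most $\abs q_p$, and those of $Z$ are $O(1)$. Apply \eqref{eq:crofton} and
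sum over $w$.

(2) For $p\notin S_0$, the semisimple parts of the elements of
$\cO(\Q_p)\cap K_p$ are integral. They form one $K_p$-class, with a centralizer
which is reductive over $\Z_p$ \cite[Proposition~7.1]{Kottwitz}. The required
measure is therefore $O(1)$ times the Liouville measure of the corresponding bad
nilpotent elements in $\fh(\Z_p)$. Rao's formula, now over $\Q_p$, bounds this
by $O(1)$ times the Haar measure of the bad elements in $\fh_{\geq2}(\Z_p)$. An
element of $\fh_{\geq2}(\Z_p)$ is good if its $\fh_2$-component reduces into the
open orbit. The complement of that orbit lies in a hypersurface of bounded
degree, which gives $O(1/p)$.

(3) Choose a smooth $\varphi\geq\mathbf1_{B_{d+2}}$, supported in $B_{d+O(1)}$,
whose left and right derivatives of each fixed order are $O(1)$. Its Schwartz
seminorms are $O((1+d)^C\ee^{d/2})$. Let $F_\varphi$ be its regular semisimple
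orbital integral, normalized by the square root of the absolute Weyl
discriminant. By Harish-Chandra \cite[Section~17]{HC}, each derivative of
$F_\varphi$ is bounded on the regular set of each Cartan subgroup by a Schwartz
seminorm of $\varphi$.

Consider one of the $O(1)$ real classes in $\cO(\R)$, represented by
$\sigma\exp e$. Semisimple descent gives $\varphi_1\in C_c^\infty(\fh)$ whose
normalized regular orbital integral at $Z$ is $F_\varphi(\sigma\exp Z)$, for $Z$
near zero. The ratio of the normalizing factors is an invariant function, equal
to $\abs{D_\cO}^{1/2}$ on the nilpotent cone. Thus the $m_\infty$-integral of
$\varphi$ over our class is the Liouville integral of $\varphi_1$ over the orbit
of $e$.

By Bouaziz \cite{Bouaziz}, an invariant distribution supported on the nilpotent
cone is a finite linear combination of limits at zero of derivatives of
normalized regular orbital integrals. The combination depends only on
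$(\fh,e)$, and there are finitely many such pairs up to conjugacy.
Harish-Chandra's bound now proves (3).
\end{proof}

\subsection{One conjugacy class}

We recall the classification of symplectic classes
\cite[Chapter~IV]{SS}. For each irreducible factor of the characteristic
polynomial and each Jordan block size there is a multiplicity space. Spaces
belonging to distinct reciprocal factors are dual to one another. For a
self-reciprocal factor other than $t-1$, the space carries a Hermitian form over
the corresponding number field. For $t-1$ it carries an alternating or quadratic
form over $\Q$. These forms determine the rational class. The centralizer is an
extension, by a unipotent group, of the product of the associated general
linear groups and isometry groups.

For $p\notin S_0$ and a good element, the same decomposition holds over $\Z_p$,
with unimodular forms and a smooth centralizer.

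\begin{lemma}\label{lem:class}
We have $\#(\cC\cap\cO)\ll q^{-\delta+\epsilon}\ee^{d/2}$.
\end{lemma}

\begin{proof}
For $\gamma\in\cC\cap\cO$, let $b$ be the product of the primes outside $S_0$ at
which $\gamma$ is bad. It divides a nonzero minor of $\Ad\gamma-1$, so
$b\leq q^C$. Fix $b$, and let $\cC_b$ be the corresponding set of elements. Let
$S$ consist of $\infty$, the primes in $S_0$, and the primes dividing $b$. The
product of the primes in $S$ is at most $q^C$, so
$C^{\abs S}\ll q^\epsilon$ for any fixed $C$.

The forms attached to an element of $\cC_b$ are unimodular outside $S$. By the
theorems of Hasse--Minkowski and Landherr, they are determined by their
completions at $S$ and, in the quadratic case, by a discriminant which is an
$S$-unit modulo squares. Hence $\cC_b$ meets $O(q^\epsilon)$ rational classes.
Fix one, with representative $\gamma_0\in\cC_b$, and let $\mathbf Z$ be the
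identity component of the centralizer of $\gamma_0$.

Let $\varphi=\prod\varphi_v$ be the following indicator function on $\cO(\A)$.
At infinity take $B_{d+2}$. At $p\in S_0$ take $K_p(q)$. At $p\mid b$ take the
bad elements, and at $p\notin S$ the good ones. Put $\Omega=B_1\times K_f$. Then
$\varphi(x^{-1}\gamma x)=1$ for $\gamma\in\cC_b$ and $x\in\Omega$. Integrating
over $\Omega$ and unfolding, we find that the number of elements of $\cC_b$ in
our rational class is
\begin{equation}\label{eq:unfold}
 \ll\int_{\mathbf Z(\A)\backslash\bG(\A)}\varphi(x^{-1}\gamma_0x)\,
 \vol\{h\in\mathbf Z(\Q)\backslash\mathbf Z(\A):hx\in\bG(\Q)\Omega\}\dd x.
\end{equation}
We use Tamagawa measures; the group $\mathbf Z$ is unimodular.

We claim that the inner volume is $O((\log q)^C)$. The rational characters of
$\mathbf Z$ come from its general linear factors and from split binary quadratic
forms. Up to finite index, they are generated by determinants on certain
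rational subspaces $E$. These are obtained from powers of the irreducible
factors evaluated at $\gamma_0$, by taking kernels, images, sums and
intersections, and by choosing an isotropic line in a split binary form.

Suppose that $\varphi(x^{-1}\gamma_0x)\neq0$ and $hx\in g\Omega$, with
$g\in\bG(\Q)$. Then $g^{-1}\gamma_0g$ is an integer matrix with entries at most
$q^C$. The subspace $g^{-1}E$ arises from this matrix by the same operations, so
its height lies in $[1,q^C]$. That height is comparable to
$\abs{\det(h|_E)}_\A^{-1}$ times a quantity independent of $h$. So, for fixed
$x$, each $\log\abs{\det(h|_E)}_\A$ is confined to an interval of length
$O(\log q)$. The norm-one quotient of $\mathbf Z$ has volume $O(1)$, because the
classical groups above have Tamagawa number at most two and unipotent groups
have Tamagawa number one \cite{Weil}. This proves the claim.

It remains to integrate $\varphi$. Let $L(s)$ be the Artin $L$-function of the
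character module of $\mathbf Z$. Let $L^{S,*}$ be the leading Laurent
coefficient at $s=1$ of its Euler product outside $S$. On
$\mathbf Z\backslash\bG$, the density defining $m_v$ is
$\abs c_v^{1/2}\abs\omega_v$, for a rational invariant form $\omega$ and some
$c\in\Q^\times$. By the product formula, the quotient measure is
\[
 L^{S,*}\prod_{v\in S}m_v\prod_{p\notin S}L_p(1)^{-1}m_p,
\]
with each $m_v$ pulled back to $\mathbf Z(\Q_v)\backslash\bG(\Q_v)$.

For $p\notin S$, the support of the integrand is $\mathbf Z(\Q_p)K_p$. This is
because unimodular lattices in a given Hermitian or quadratic space are
isometric, and in the quadratic case have isometries of determinant $-1$. The
density is a unit at a good element. Hence the local integral is
\[
 \frac{\#\bG(\mathbb F_p)\,p^{-\dim\bG}}
      {\#\mathbf Z(\mathbb F_p)\,p^{-\dim\mathbf Z}}
 =L_p(1)\bigl(1+O(p^{-2})\bigr).
\]
The function $L(s)$ is a product of $O(1)$ Dedekind zeta functions and quadratic
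Hecke $L$-functions, of bounded degree and unramified outside $S$. Their
conductors are at most $q^C$, so convexity gives $L^{S,*}\ll q^\epsilon$.

For $v\in S$, the map from $\mathbf Z(\Q_v)\backslash\bG(\Q_v)$ to $\cO(\Q_v)$
has bounded fibres, and Lemma~\ref{lem:local} applies. Altogether,
\[
 \#\cC_b\ll q^\epsilon\,q^{-\delta}\,b^{-1}\,\ee^{d/2}.
\]
Sum over $b\leq q^C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:symplectic}]
For each $s\leq n$, multiply the bounds of Lemmas~\ref{lem:polynomials}
and~\ref{lem:class}. By \eqref{eq:delta}, the product is
$O(q^{2\epsilon}\ee^{d/2})$.
\end{proof}

\section{Proof of the density theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first obtain the bounds with exponent $1+\epsilon$. Let $u$ be a smooth
probability density supported close to the identity, in terms of $\cF$ and $L$.
Then $f=e_\cF*u*e_\cF$ is a test function. It satisfies $\norm{\pi(f)}\geq1/2$
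on $\cA(\cF,L)$, because unit vectors with $K$-types in $\cF$ have uniformly
bounded derivatives there. For $\cA_L$ use instead the function $u_L$ from the
proof of Proposition~\ref{prop:spherical}. Proposition~\ref{prop:count} with
$\mu=1/2$ now proves all three parts when $1-2/p\leq2\epsilon$, or
$\vartheta(\pi)\leq2\epsilon$, after $\epsilon$ is rescaled.

For part~(1) with $\vartheta(\pi)>2\epsilon$, take
$\theta'=\vartheta(\pi)-\epsilon$. Lemma~\ref{lem:one} gives a test function of
some radius $R$ which amplifies $\pi$ at rate $\theta'$.
Proposition~\ref{prop:count}, with $\mu=4\ee^{\theta'R/2}$, gives
\[
 m_\disc(\pi,\Gamma_N)\ll_{\pi,\epsilon}V_N^{1-\alpha\theta'+\epsilon}
 \leq V_N^{1-\alpha\vartheta(\pi)+2\epsilon}.
\]

For parts~(2) and~(3) with $1-2/p>2\epsilon$, let $\theta$ be the largest
integer multiple of $\epsilon$ not exceeding $1-2/p$, and put
$\theta'=\theta-\epsilon$. Only finitely many $\theta$ occur, so the constants
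will be independent of $p$. Every representation being counted has
$\vartheta(\pi)\geq\theta$. It is therefore amplified at rate $\theta'$ by one
of the test functions of Proposition~\ref{prop:compact} in part~(2), and of
Proposition~\ref{prop:spherical} in part~(3).

Apply Proposition~\ref{prop:count} to each of these functions and add the
results. The exponent of $V_N$ is at most $1-\alpha(1-2/p)+3\epsilon$. In
part~(3) the types do not depend on $L$, so the only dependence on $L$ is
$\norm f_2^2L^\epsilon\ll L^{\frac12\dim(G/K)+\epsilon}$. Rescaling $\epsilon$
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:siegel}]
The group $\Gamma(q)$ is normal in $\Sp_{2n}(\Z)$, and $V_q\geq q$. So
Proposition~\ref{prop:symplectic} is the weak injective radius property with
$\alpha=1$. Apply Theorem~\ref{thm:main}, noting that $\dim(G/K)=n(n+1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
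By \cite[Theorem~2.3]{GK}, which rests on \cite{FL}, the congruence subgroups of
$\Gamma_1$ have the weak injective radius property with some parameter
$\alpha(\Gamma_1)>0$. Apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
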